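\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{defin}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{Th}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cons}{Corollary}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\oo}{\mathcal O}
\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\W}{\mathcal W}
\newcommand{\T}{\mathcal T}
\newcommand{\B}{\mathcal B}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\SSS}{\mathcal S}
\newcommand{\LL}{\mathcal L}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Fr}{Fr}

\begin{document}

\title{A local formula for families of curves and a Madsen--Weiss theorem at the characteristic}
\author{Claude}
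\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Mb_{g,n}$ be the moduli stack of stable curves over an algebraically closed field of characteristic $p>2$. We compute its \'etale cohomology $H^q(\Mb_{g,n},\F_p)$ for $g\ge 3q+1$. It is isomorphic to the cohomology of the finite group $\GL_{2g}(\F_\ell)$, where $\ell$ is an odd prime generating $(\Z/p^2)^*$. Thus the stable cohomology is that of the image of $J$. The proof rests on a local formula, which reduces the stable homology to that of the Artin--Schreier curves $y^p-y=f(x)$ attached to automorphisms of order $p$ of the formal disc. We show that the compactified moduli stack of these curves has, in all degrees, the mod $p$ cohomology of a finite general linear group.
\end{abstract}

\section{Introduction}

In this paper we determine, in a stable range, all characteristic classes with coefficients in $\F_p$ of families of stable curves in characteristic $p>2$. The main step is to show that these classes are local: they are detected by automorphisms of order $p$ of the formal disc.

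\subsection{The Riemann--Roch theorem and invariants of families of curves}

For a smooth proper family of connected curves $\pi:X\to S$ and a line bundle $L$ on $X$, Deligne~\cite{De} gave a functorial isomorphism
$$
(\det R\pi_*L)^{\otimes 12}\simeq\langle L,L\rangle^{\otimes 6}\otimes\langle L,\omega\rangle^{\otimes -6}\otimes\langle\omega,\omega\rangle .
$$
Its origin in the geometry of a small disc was found, on the level of Lie algebras, in~\cite{ADKP} and~\cite{BS}. Osipov~\cite{O1} passed from Lie algebras to groups. He showed that the units and the automorphisms of the punctured formal disc reglue curves and line bundles over any commutative ring. Over $\mathbb Q$, he proved that Deligne's formula already holds between central extensions of this group. See also~\cite{O2}.

Two general questions lie behind these works. What are all the invariants that can be attached functorially to a family of curves? Do they all come from the disc?

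For singular cohomology over $\mathbb C$, in large genus, both questions are answered by the theorems of Harer~\cite{Ha} and Madsen--Weiss~\cite{MW}. The cohomology of $\M_g$ stabilizes, and the limit is the cohomology of an infinite loop space built from the classifying space of oriented discs. Galatius~\cite{Ga} computed this limit modulo $p$, and Ebert and Giansiracusa~\cite{EG} found many further classes on $\Mb_{g,n}$. By specialization these results carry over to characteristic $p$, provided that the coefficients are prime to $p$.

For coefficients in $\F_p$ specialization fails, and neither topology nor Lie algebras can be used. To our knowledge, neither stability nor the stable cohomology was known in this case.

\subsection{The main result}

Let $k$ be an algebraically closed field of characteristic $p>2$, and let $\ell$ be an odd prime that generates $(\Z/p^2)^*$. The monodromy on the $\ell$-torsion of the Jacobian gives a homomorphism
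\begin{equation}\label{chi}
\chi^*:H^q(\GL_{2g}(\F_\ell),\F_p)\longrightarrow H^q_{\text{\'et}}(\Mb_{g,n,k},\F_p).
\end{equation}
We prove in Theorem~\ref{main} that
\begin{center}
{\em $\chi^*$ is an isomorphism for all $g\ge2$, $n\ge0$ and $q\le (g-1)/3$.}
\end{center}
By Quillen's computation~\cite{Q}, the cohomology ring in this range is therefore
\begin{equation}\label{ring}
\F_p[c_1,c_2,\ldots]\otimes\Lambda[e_1,e_2,\ldots],\qquad \deg c_j=2j(p-1),\quad \deg e_j=2j(p-1)-1 .
\end{equation}
This is the cohomology of the connected image of $J$ space at $p$. One consequence is that $H^{2p-3}(\Mb_{g,n},\oo)\ne0$ for large $g$, in contrast with characteristic zero.

We work with the proper stack $\Mb_{g,n}$, because $\F_p$-cohomology of open varieties is usually infinite-dimensional. We make no claim about the ordinary cohomology of $\M_{g,n}$, or about $p=2$.

\subsection{The local side: Artin--Schreier tails}

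Every automorphism of order $p$ of the formal disc is the completion at infinity of the automorphism $\sigma:y\mapsto y+1$ of a curve $y^p-y=f(x)$, where $f$ is a polynomial, see~\cite{Hb,Ka}. We call such a curve a {\em tail} if its genus is positive. Let $\T_n$ be the proper stack of stable pointed curves of genus $n(p-1)/2$ that consist of tails attached to a tree of lines. In Theorem~\ref{tails} we show that, in all degrees,
$$
H^*(\T_n,\F_p)\simeq H^*(\GL_n(\F_{\ell^{p-1}}),\F_p).
$$

Moduli of Artin--Schreier curves and their degenerations were studied in~\cite{PZ,Da}. It turns out that the only tails which contribute to the cohomology are the supersingular curves of van der Geer and van der Vlugt~\cite{GV}. Their Heisenberg groups of automorphisms play a role similar to that of the Heisenberg subgroups of $U(n)$ in the study of the rank filtration of Arone and Lesh~\cite{AL}.

\subsection{The local formula}

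Here is the motivation for the step from global to local. Let $f$ be a function on a curve $C$, and consider the covers $y^p-y=cf$. For $c=0$ we get $p$ copies of $C$. When $c\to\infty$, the cover becomes purely inseparable, and the remaining genus is concentrated over finitely many points of $C$. This is the deformation behind Laumon's principle of stationary phase~\cite{La}. It suggests a relation
$$
p\cdot[C]=[C^{(1/p)}]+[\text{tails}],
$$
which can be solved for $[C]$ modulo $p$. Formula~\eqref{locform} is the precise form of this relation in homology.

We prove the formula without choosing $f$. A $\Z/p$-cover can be reglued at a branch point by the local covers $y^p-y=c/t$. These are parametrized by an affine line, and $H^*_c(\A^1,\F_p)=0$. For this reason almost all strata of the stack of $\Z/p$-covers are invisible in cohomology.

\subsection{Organization of the paper}

Section~\ref{S2} contains conventions and a vanishing theorem for $\M_{g,n}$.

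In Section~\ref{S3} we prove that the homology of $\Mb_{g,n}$ stabilizes in $g$ and in $n$.

In Section~\ref{S4} we reduce the stack of curves with an automorphism of order $p$ to tails.

In Section~\ref{S5} we compute the cohomology of $\T_n$.

In Section~\ref{S6} we prove the local formula and the main theorem.

\section{Cohomology with coefficients in $\F_p$}\label{S2}

We keep $k$, $p$, $\ell$ as above. Put $\K=\F_\ell(\zeta)$, where $\zeta$ is a primitive $p$th root of unity. Then $[\K:\F_\ell]=p-1$, and $\langle\zeta\rangle$ is the Sylow $p$-subgroup of $\K^*$.

\subsection{Conventions and general facts}

Unless we say otherwise, a stack is a separated Deligne--Mumford stack of finite type over $k$. Cohomology without indicated coefficients is \'etale (or group) cohomology with coefficients in $\F_p$. The groups $H^*_c(X)$ are computed on the coarse space of $X$, using the derived direct image of $\F_p$. For proper $X$ we write $H_q(X)$ for the dual of the finite-dimensional space $H^q(X)$.

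Universal homeomorphisms do not change these groups. So we give all stacks their reduced structure, and we test moduli problems on perfect schemes whenever $p$th roots are needed. A proper morphism is called an {\em equivalence} if it induces an isomorphism on $H^*_c$.

Proper base change and the K\"unneth formula for $H^*_c$ hold for $p$-torsion coefficients, see~\cite[XII, XVII]{SGA4} and~\cite{Ol}. With the usual spectral sequences they give the following facts.

\begin{enumerate}
\item[(F1)] Let $d\le\infty$. The property that $H^q_c=0$ for $q<d$ passes from the strata of a finite stratification to the whole stack. It also passes from $X$ to $X\times X'$, and to $[X/G]$ for a finite group $G$.
\item[(F2)] Suppose that $X$ maps to an algebraic stack of finite type with finite automorphism groups, and that $H^*_c$ vanishes for all geometric fibres. Then $H^*_c(X)=0$.
\item[(F3)] A proper morphism $X\to Y$ is an equivalence if, for every geometric point $y$ of $Y$, the map $H^*(\Aut y)\to H^*([X_y/\Aut y])$ is bijective. This holds when the fibres $X_y$ are acyclic.
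\item[(F4)] Morphisms of proper stacks that belong to one family with a connected proper base induce the same map on homology.
\end{enumerate}

For a proper curve $C$, the Artin--Schreier sequence gives $H^q(C)=0$ for $q\ge2$. It also shows that a nodal curve of arithmetic genus $0$ is acyclic. Hence all $\Mb_{0,n}$ are acyclic. We let $\Mb_{0,2}$ be a point.

\begin{lemma}\label{line}
Let $L\to\A^1$ be a finite \'etale cover whose monodromy group is a $p$-group. Then $H^*_c(L)=0$.
\end{lemma}
\begin{proof}
We have $H^*_c(\A^1)=0$, because $\PP^1$ is acyclic. The direct image of $\F_p$ from $L$ is an iterated extension of constant sheaves.
\end{proof}

For a scheme $U$ we write $\cd U$ for its cohomological dimension with respect to quasi-coherent sheaves.

\begin{lemma}\label{cdlem}
If $U$ is smooth and quasi-projective of pure dimension $d$, then $H^q_c(U)=0$ for $q<d-\cd U$.
\end{lemma}
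\begin{proof}
Let $j:U\to X$ be a projective compactification, and let $I$ be the ideal of $X\setminus U$. By Grothendieck duality, $\varinjlim_m H^q(X,I^m)^\vee=H^{d-q}(U,\omega_U)$. So for $q<d-\cd U$ the map $H^q(X,I^m)\to H^q(X,I)$ is zero when $m$ is large. The $e$th power of Frobenius on $I$ factors through $I^{p^e}$. Hence Frobenius is nilpotent on $H^q(X,I)$ in this range. Now use the exact sequence $0\to j_!\F_p\to I\xrightarrow{F-1}I\to0$.
\end{proof}

\subsection{Smooth curves}

We bound the cohomological dimension by means of a stratification with affine strata, in the spirit of~\cite{Lo}. We use two known facts about the universal curve $\pi$ over $\Mb_{g,n}$ and its logarithmic dualizing sheaf $\omega_{\log}$. The class $\kappa=\pi_*(c_1(\omega_{\log})^2)$ is ample~\cite{Co}. In characteristic $p$ the bundle $\omega_{\log}$ is semi-ample~\cite[Theorem 0.4]{Ke}.

\begin{prop}\label{smooth}
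For $n\ge1$ and $q<g/2$ we have $H^q_c(\M_{g,n})=0$.
\end{prop}
\begin{proof}
Let $M_{g,n}$ be the scheme of smooth pointed curves with a basis of $\Jac[\ell]$. For $g=0$ there is nothing to prove, and $M_{1,n}$ is affine of positive dimension. Let $g\ge2$. We will show that $\cd M_{g,n}\le2g-1$. By Lemma~\ref{cdlem} and (F1) this gives the vanishing for $q<g+n-2$, which is enough. Recall that $\cd$ is unchanged by finite surjective morphisms~\cite[Proposition 1.1]{Ht}.

\smallskip
{\em Reduction to $n=2$.} The morphism $M_{g,n}\to M_{g,1}$ is affine, so $\cd M_{g,n}\le\cd M_{g,1}$. On the universal curve over $\Mb_{g,1}$ the bundle $\omega_{\log}$ is trivial along the marked section. Since it is semi-ample, some power of it has a section that equals $1$ there. The zeros of this section give a closed subscheme of $M_{g,2}$ which is finite and surjective over $M_{g,1}$. Hence $\cd M_{g,1}\le\cd M_{g,2}$.

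\smallskip
{\em A logarithmic differential.} On $\Mb_{g,2}$ the bundle $\mathcal E=\pi_*\omega(x_1+x_2)$ is dual to $R^1\pi_*\oo(-x_1-x_2)$. The dual of Frobenius is a map $V:\mathcal E\to F^*\mathcal E$, compatible with the surjection $\mathrm{res}_{x_1}:\mathcal E\to\oo$. Let $\mathcal Z$ be the locus in the total space of $\mathcal E$ given by
$$
V\eta=F^*\eta,\qquad \mathrm{res}_{x_1}\eta=1 .
$$
Locally it is given by $g$ equations $u_i^p=v_{i0}+\sum_j v_{ij}u_j$ in $g$ unknowns. So $\mathcal Z$ is finite and surjective over $\Mb_{g,2}$.

Let $Z$ be the pullback of $\mathcal Z$ to $M_{g,2}$. At each point of $Z$ the form $\eta$ has $2g$ zeros, counted with multiplicities. Let $Z_s$ be the locus where it has exactly $s$ distinct zeros, $1\le s\le2g$. The sets $Z_1\cup\dots\cup Z_s$ are closed. If $j:U\to X$ is an affine open subscheme of a separated scheme, then the map $\mathcal F\to j_*j^*\mathcal F$ shows that $\cd X\le\cd(X\setminus U)+1$. So it suffices to prove that each $Z_s$ is affine.

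\smallskip
{\em The strata are affine.} By Chevalley's theorem we may pass to finite covers and to irreducible components. We therefore order the zeros $z_1,\dots,z_s$ and fix their multiplicities $m_i$. Take the closure of a component of this locus in $\mathcal Z\times_{\Mb_{g,2}}\Mb_{g,2+s}$. Let $\overline S$ be a normal projective variety that is finite and surjective over this closure. We must show that the open subset $S\subset\overline S$ of smooth curves is affine.

The form $\eta$ is a regular section of $\omega_{\log}$ on the whole stable $(2+s)$-pointed curve over $\overline S$. Its divisor is $\sum(m_i+1)z_i+E$, where $E$ is effective and lies over $\overline S\setminus S$. Since $\omega_{\log}$ is trivial along each $z_i$, we get
$$
\kappa=\pi_*(c_1(\omega_{\log})\cdot E).
$$
The bundle $\omega_{\log}$ is relatively ample, so the right hand side is an effective divisor disjoint from $S$. It is ample, because $\overline S$ is finite over $\Mb_{g,2+s}$. Hence $S$ is the complement of a Cartier divisor in an affine variety, and so it is affine.
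\end{proof}

\section{Stability}\label{S3}

We prove stability by resolving $\Mb_{g,n}$ by non-separating nodes. The spectral sequence is modelled on those used for mapping class groups and for graphs, see~\cite{Ha,HV,RW}.

Attaching two pointed curves to the points $0$ and $1$ of $\PP^1$, and marking $\infty$, gives morphisms $\Mb_{g,1}\times\Mb_{h,1}\to\Mb_{g+h,1}$. By (F4) they define an associative and graded commutative product on $\bigoplus_{g\ge1}H_*(\Mb_{g,1})$. We call multiplication by the class of a point of $\Mb_{1,1}$ the {\em stabilization map}.

\subsection{Resolution by nodes}

Let $I$ be a finite set of marked points with a chosen element $o$. For $s\ge-1$ let $X_s$ be the stack of curves in $\Mb_{g,I}$ together with an ordered list of $s+1$ distinct nodes and an order of the branches at each of them, such that the normalization at these nodes is connected. Thus
$$
X_s=\Mb_{g-s-1,\,|I|+2s+2},\qquad X_{-1}=\Mb_{g,I}.
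$$
This is an augmented semi-simplicial stack, and each $X_s$ is finite over $X_{-1}$.

\begin{lemma}\label{ss}
In the spectral sequence $E^1_{s,t}=H_t(X_s)$, $s\ge-1$, we have $E^\infty_{s,t}=0$ for $s+t<g/2-1$.
\end{lemma}
\begin{proof}
The abutment is dual to the hypercohomology of the complex on $\Mb_{g,I}$ whose term of degree $s$ is the direct image of $\F_p$ from $X_s$.

Consider the stratum of curves with a given dual graph, of first Betti number $b$. The sets of distinct edges, each with an orientation, whose removal leaves the graph connected are the independent sets of a matroid of rank $b$. So they form a Cohen--Macaulay complex of dimension $b-1$. The semi-simplicial set of its ordered simplices is then $(b-2)$-connected~\cite[Proposition 2.14]{RW}. Hence on this stratum our complex has a single cohomology sheaf, in degree $b-1$.

This sheaf is constant on the Galois cover $\prod_v\M_{g_v,n_v}$ of the stratum, where $\sum g_v=g-b$ and all $n_v\ge1$. By Proposition~\ref{smooth}, the stratum contributes only in degrees at least $b-1+(g-b)/2\ge g/2-1$.
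\end{proof}

\subsection{Marked points and genus}

For $i\in I\setminus\{o\}$ let $\epsilon_i$ be the endomorphism of $\Mb_{g,I}$ that forgets the point $i$ and then puts it back on a new line together with $o$. By (F4) the $\epsilon_i$ induce commuting idempotents on homology. They commute with gluing and with forgetting other points, and so they act on the spectral sequence of Lemma~\ref{ss}. For a non-empty subset $S\subset I\setminus\{o\}$ put
$$
\Pi_S=\prod_{i\in S}(1-\epsilon_i),\qquad K^S_q(g,I)=\Pi_S\, H_q(\Mb_{g,I}).
$$

\begin{lemma}\label{cross}
We have $K^S_q(g,I)=0$ if $q<|S|$, and also if $g\ge3q+1-|S|$.
\end{lemma}
\begin{proof}
Let $\pi:\mathcal C\to\Mb_{g,I\setminus S}$ be the universal curve. The fibres of the contraction $\Mb_{g,I}\to\mathcal C^S$ to the fibre power are products of spaces $\Mb_{0,m}$, so it is an equivalence. The section $o$ splits $R\pi_*\F_p$ as $\F_p\oplus R^1\pi_*\F_p[-1]$. The idempotent $\Pi_S$ corresponds to the summand $(R^1\pi_*\F_p)^{\otimes S}[-|S|]$. This proves the first statement.

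We prove the second one by induction on $q-|S|$. We may assume that $q\ge|S|$, so that $g>2q$. Apply $\Pi_S$ to the spectral sequence. The terms $\Pi_SE^1_{s,q-s}$ with $s\ge1$ vanish by induction, and $E^\infty_{-1,q}=0$. Hence gluing two points $a,b$ gives a surjection
$$
\xi:K^S_q(g-1,I\cup\{a,b\})\longrightarrow K^S_q(g,I).
$$
By induction, applied to $S\cup\{a\}$ and $S\cup\{b\}$, both $\epsilon_a$ and $\epsilon_b$ act as the identity on the source of $\xi$. So the map $\varphi$ that forgets $a$ and $b$ is injective on this source.

Choose $z\in S$. Let $\iota:\Mb_{g-1,I}\to\Mb_{g-1,I\cup\{a,b\}}$ put $a$ on a new line together with $o$, and $b$ on a new line together with $z$. For $u$ in the source of $\xi$ we have $\varphi\,\Pi_S\,\iota\varphi u=\varphi u$. Hence $u=\Pi_S\,\iota\varphi u$ and $\xi u=\Pi_S\,\xi\iota\,\varphi u$.

The morphism $\xi\iota$ attaches a fixed curve from $\Mb_{0,4}$ along two of its marked points, and calls the other two $o$ and $z$. By (F4) we may replace this curve by the one on which $o$ and $z$ share a component. So $\epsilon_z\xi\iota=\xi\iota$ on homology, and $\xi u=0$.
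\end{proof}

\begin{Th}\label{stab}
\begin{enumerate}
\item Let $g\ge\max(3q,1)$ and $(g,n)\ne(1,0)$. Then forgetting a point induces an isomorphism $H_q(\Mb_{g,n+1})\to H_q(\Mb_{g,n})$.
\item For $g\ge3q+1$ the stabilization map $H_q(\Mb_{g,1})\to H_q(\Mb_{g+1,1})$ is an isomorphism.
\end{enumerate}
\end{Th}
\begin{proof}
1. For $n\ge1$ the map is surjective with kernel $K_q^{\{i\}}$, and Lemma~\ref{cross} applies. For $n=0$ we use cohomological descent along $\mathcal C\to\Mb_g$. For $t\le q$ all face maps of the simplicial group $H_t(\mathcal C^{\bullet+1})=H_t(\Mb_{g,\bullet+1})$ are bijective. So this simplicial group is constant, and the statement follows.

2. We use induction on $q$; the case $q=0$ is clear. Let $q\ge1$, and take the spectral sequence for $\Mb_{g+1,1}$. By Lemma~\ref{ss} we have $E^\infty_{-1,q}=E^\infty_{0,q}=0$.

The face maps $X_s\to X_{s-1}$ differ by permutations of marked points other than $o$. By item 1 they all induce the same map on $H_t$ if the genus $g-s$ of $X_s$ is at least $\max(3t,1)$. This map is identified with the stabilization map. For $t<q$ and $s+t\le q+2$ we have $g-s\ge3t+1$. So in this region the differentials $d^1$ are alternately zero and bijective, and $E^2_{s,t}=0$ for $t<q$ and $s+t\le q+1$.

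It follows that $E^1_{1,q}\to E^1_{0,q}\to E^1_{-1,q}\to0$ is exact. The first arrow is zero, since $g-1\ge3q$. The second arrow is the stabilization map.
\end{proof}

\section{Curves with an automorphism of order $p$}\label{S4}

We study triples $(Y,o,\sigma)$, where $(Y,o)$ is a stable pointed curve and $\sigma$ is an automorphism of it with $\sigma^p=1$. We allow $\sigma$ to act trivially on some components. Since $p$ is odd, $\sigma$ preserves both branches at every node that it fixes.

\subsection{The quotient}

\begin{lemma}\label{quot}
Let $Y$ be a projective family of nodal curves over a reduced excellent $k$-scheme $S$, with an automorphism $\sigma$ such that $\sigma^p=1$. Let $\overline Y$ be the space $Y/\sigma$ with the sheaf of $\oo_S$-algebras generated by the coefficients of the polynomials $\prod_{i=0}^{p-1}(T-\sigma^if)$, $f\in\oo_Y$. Then $\overline Y$ is a family of nodal curves, and its formation commutes with base change to reduced schemes. The morphism $Y\to\overline Y$ is a $\Z/p$-torsor away from the fixed points. On a component of a fibre where $\sigma$ is trivial, it is the relative Frobenius morphism.
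\end{lemma}
\begin{proof}
Only fixed points need attention. We may take $S=\mathrm{Spec}\,R$, where $R$ is complete local with algebraically closed residue field. Write $Nf=\prod_i\sigma^if$. The completed local ring $B$ of $Y$ is $R[[t]]$ or $R[[u,v]]/(uv-c)$. Accordingly, let $B'$ be $R[[Nt]]$ or $R[[Nu,Nv]]/(Nu\,Nv-c^p)$.

The map $B'\to B$ is finite, and it is injective modulo the maximal ideal of $R$. So it is injective with $R$-flat cokernel. All statements follow once we know that the coefficients in question lie in $B'$. By flatness it is enough to check this when $R$ is a normal domain. If $c=0$, we may treat the two branches separately. Then $B'$ is normal and $B$ is a domain of degree $p$ over it. So either $B'=B^\sigma$, or $\sigma$ is trivial and the polynomial is $T^p-f^p$ with $f^p\in B'$.
\end{proof}

For $n\ge1$ let $\W_{g,n}$ be the stack of triples $(Y,o,\sigma)$ such that $\overline Y$ has genus $g$ and $Y$ has genus $g+n(p-1)/2$. It is finite over a stack of stable pointed curves, so it is proper. For $g\ge1$ the stable model of $(\overline Y,o)$ defines a morphism
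\begin{equation}\label{alpha}
\alpha:\W_{g,n}\longrightarrow\Mb_{g,1}.
\end{equation}

\subsection{Blocks and regluing}

Consider a $\Z/p$-torsor on the complement of a section $\{t=0\}$ of a smooth curve over a perfect ring. \'Etale locally near the section it has the form $y^p-y=\sum a_jt^{-j}$, where $j>0$ and $p\nmid j$. The sum is unique, and we call it the {\em polar part}. Over a field, the largest $j$ that occurs is the {\em conductor}; it is $0$ for an unramified torsor. The polar parts $c/t$ form a line that does not depend on $t$.

Normalize $Y$ at all nodes fixed by $\sigma$. We call the connected components of the result the {\em blocks} of $Y$. Each block contains a fixed point, and so it is $\sigma$-stable. A block is either a smooth curve with trivial action, or it has finitely many fixed points, all of them smooth. In the second case we call it {\em active}.

Let $\B(h;m_1,\dots,m_r)$ be the stack of active blocks with quotient of arithmetic genus $h$ and with $r\ge1$ ordered fixed points of conductors $m_i$. If $(h,r)=(0,1)$, stability forces the block to be a smooth curve
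\begin{equation}\label{tail}
y^p-y=f(x),\qquad f\in k[x],\quad m=\deg f\ge2,\quad p\nmid m,
\end{equation}
with $\sigma(y)=y+1$ and with fixed point $\infty$.

\begin{defin}
The curve~\eqref{tail} with its automorphism $\sigma$ is called a tail of rank $m-1$. Its genus is $(m-1)(p-1)/2$.
\end{defin}

\begin{prop}\label{blocks}
If $(h,r)\ne(0,1)$, then $H^*_c(\B(h;m_1,\dots,m_r))=0$.
\end{prop}
\begin{proof}
We denote this stack by $\B$.

\smallskip
{\em Description by torsors.} A block is determined by its quotient $D$, the branch points $b_i\in D$, and a torsor $\tau$ on $D\setminus\{b_1,\dots,b_r\}$ with conductors $m_i$. This holds also in families over perfect bases, because near $b_i$ the cover is \'etale locally $y^p-y=t^{-m_i}$. Below, a component means a component of the normalization. Its special points are the $b_i$ and the preimages of nodes. Stability of the block is equivalent to the following condition:
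\begin{itemize}
\item[$(*)$] every rational component of $D$ that contains no $b_i$ has at least three special points.
\end{itemize}
Indeed, $\tau$ is trivial over such a component. Any other rational component of the block has one fixed point. Since $(h,r)\ne(0,1)$, it also carries a free orbit of nodes, and this orbit has $p\ge3$ elements.

\smallskip
{\em The case $m_1=1$.} In this case we change the description. If $b_1$ lies on a rational component whose only other special point is a node, we contract this component, as in~\cite{Kn}. After the contraction $\tau$ has conductor $0$ at $b_1$. Conversely, suppose that the polar part at $b_1$ is $c/t$, where the function $c$ on the base may vanish. Near $b_1$ we replace $D$ by $\{tx=c\}\subset D\times\PP^1_x$. We move $b_1$ to $x=\infty$, and we extend $\tau$ by the equation $y^p-y=x$.

These constructions are mutually inverse in families. For near a contracted component the curve has the form $\{tx=c'\}$, and $\tau$ has the form $y^p-y=ux$ with a unit $u$ on the base, so that $c=uc'$. Thus for $m_1=1$ the stack $\B$ classifies data $(D,b_i,\tau)$ that satisfy $(*)$, have no component to be contracted, and have conductor {\em at most} $1$ at $b_1$.

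\smallskip
{\em Regluing at $b_1$.} Now, for any $m_1$, the conditions on $(D,b_i,\tau)$ are preserved when we add $c/t$ to the polar part at $b_1$. Let $\B\to\B^\flat$ be the morphism that remembers only $(D,b_i)$, the polar parts at $b_2,\dots,b_r$, and the polar part at $b_1$ modulo the line of all $c/t$.

The automorphism groups in $\B^\flat$ are finite. Indeed, a rational component with fewer than three special points has exactly two. At one of them a non-zero polar part is remembered, and its stabilizer in $\mathbb G_m$ is finite.

Since $H^2(D)=0$, any collection of polar parts comes from a torsor on $D\setminus\{b_i\}$, which is unique up to the $p$-group $H^1(D)$. By proper base change this remains true \'etale locally in families. So a geometric fibre of $\B\to\B^\flat$ is a $\Z/p$-gerbe over an $H^1(D)$-torsor over $\A^1$. The higher direct images of $\F_p$ from the gerbe to the torsor are constant. We conclude by Lemma~\ref{line} and (F2).
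\end{proof}

\subsection{Reduction to tails}

Let $\T_n\subset\W_{0,n}$ be the locus where all active blocks are tails. Its points are obtained by attaching $s\ge1$ tails of total rank $n$ to a curve from $\Mb_{0,1+s}$ with trivial action. For $s=1$ this means a single tail, marked at $\infty$.

\begin{lemma}\label{Tclosed}
The locus $\T_n$ consists of the curves of $p$-rank zero in $\W_{0,n}$. In particular, it is proper.
\end{lemma}
\begin{proof}
By the Deuring--Shafarevich formula, a connected smooth $\Z/p$-cover of $\PP^1$ has $p$-rank zero if and only if it has exactly one branch point. So the curves in $\T_n$ have $p$-rank zero.

Conversely, let $Y$ have $p$-rank zero. Then its dual graph is a tree. A node that is not fixed would cut off a subcurve that does not contain $o$ and is disjoint from its translates. This subcurve embeds in $\overline Y$, so it has genus $0$, which contradicts stability. Hence all nodes are fixed. So $\sigma$ is trivial on the rational components, and the other components are tails.
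\end{proof}

For $g\ge1$ let $\mu:\Mb_{g,1}\times\T_n\to\W_{g,n}$ be the morphism that attaches both curves to a line. Here $\sigma$ acts trivially on the line and on the first curve.

\begin{Th}\label{reduce}
The inclusion $\T_n\to\W_{0,n}$ is an equivalence. For $g\ge\max(3q,1)$ the morphism $\mu$ is surjective on $H_q$.
\end{Th}
\begin{proof}
The fixed nodes form a finite unramified scheme over $\W_{g,n}$. On a locus where their number is constant, this scheme is \'etale, and the blocks vary in families. The fixed scheme in a family of active blocks is a relative divisor with multiplicities $m_i+1$, and we stratify further by these multiplicities. Each resulting stratum is a union of quotients by finite groups of products of stacks $\M_{h,r}$ and $\B(h;m_1,\dots,m_r)$.

Let $\W'\subset\W_{g,n}$ be the locus where all active blocks are tails. It is closed, being the union of the images of the proper stacks $\Mb_{g,1+s}\times\prod_{i=1}^s\T_{n_i}$. By Proposition~\ref{blocks} and (F1), the inclusion of $\W'$ is an equivalence. For $g=0$ this is the first statement.

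Let $g\ge1$. The morphism $\mu$ identifies its source with a closed substack of $\W'$. We stratify $\W'$ by the ranks of the tails. A stratum is the quotient of $\Mb_{g,1+s}\times\prod_i\B(0;m_i)$ by a finite group. The image of $\mu$ is cut out in it by the closed substack $\Mb_{g,1}\times\Mb_{0,1+s}$ of $\Mb_{g,1+s}$. Restriction of cohomology to this substack is surjective in all degrees, because the forgetful map provides a splitting. By Theorem~\ref{stab} it is bijective in degrees at most $q$. By (F1), the complement of the image of $\mu$ in $\W'$ has $H^i_c=0$ for $i\le q$. So $\mu$ is injective on $H^q$.
\end{proof}

\section{Cohomology of the stack of tails}\label{S5}

For a curve $Y$ in $\T_n$ the group $\Jac(Y)[\ell]$ is a $\K$-vector space of dimension $n$, with $\zeta$ acting as $\sigma$. This defines a morphism $\T_n\to B\GL_n(\K)$. We will prove that it is an equivalence.

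\subsection{Quadratic tails}

For polynomials we write $f\equiv f_1$ if $f-f_1=h^p-h$ with $h\in k[x]$. Each class contains a unique {\em reduced} polynomial, that is, one in which all exponents are prime to $p$.

\begin{defin}
The tail~\eqref{tail} is quadratic if for every $b\in k$ we have $f(x+b)-f(x)\equiv cx$ for some $c\in k$.
\end{defin}

An automorphism of a tail $Y$ that commutes with $\sigma$ induces an affine transformation of the $x$-line. Those that induce translations form a normal Sylow $p$-subgroup $\Gamma_Y$. It is a central extension of the group $E_Y=\{b\mid f(x+b)\equiv f(x)\}$ by $\langle\sigma\rangle$. The next lemma is essentially known, see~\cite{GV,LM}. We give a short proof.

\begin{lemma}\label{quad}
Let $Y$ be a tail of rank $n$.
\begin{enumerate}
\item If $Y$ is quadratic, then $n$ is a power of $p$, $|E_Y|=n^2$, and $\Gamma_Y$ has exponent $p$. Otherwise $|E_Y|<n^2$.
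\item Every $\gamma\in\Gamma_Y\setminus\langle\sigma\rangle$ fixes $\infty$ with multiplicity $2$.
\item The group $\Gamma_Y$ acts absolutely irreducibly on the $\K$-space $\Jac(Y)[\ell]$ if and only if $Y$ is quadratic.
\end{enumerate}
\end{lemma}
\begin{proof}
1. Let $f$ be reduced, of degree $m=n+1$. The coefficient $c_s(b)$ of $x^s$ in $f(x+b)-f(x)$ is a polynomial in $b$ of degree at most $m-s$. For $p\nmid j$ the coefficient of $x^j$ in the reduced form of this difference is
$$
\phi_j(b)=\sum_{i=0}^{I}c_{jp^i}(b)^{1/p^i},
$$
where $I$ is maximal with $jp^I\le n$. So $\phi_j^{p^I}$ is a polynomial of degree at most $(m-j)n/j$. If $Y$ is not quadratic, then $\phi_j\ne0$ for some $j\ge2$, and hence $|E_Y|<n^2$.

If $Y$ is quadratic, then $\phi_1$ is additive. The polynomial $\phi_1^{p^I}$ has degree exactly $np^I$, so $n=p^e$ for some $e$. The monomial $x^{p^e+1}$ itself satisfies the condition in the definition. Subtracting the leading term and repeating, we get
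$$
f=\sum_{i=0}^ea_ix^{p^i+1}+cx,\qquad \phi_1(b)=\sum_{i=0}^e\left(a_ib^{p^i}+(a_ib)^{1/p^i}\right).
$$
Thus $\phi_1^{p^e}$ is separable of degree $n^2$, and $|E_Y|=n^2$.

After a translation we have $c=0$. Then $x\mapsto-x$ is an automorphism commuting with $\sigma$. It conjugates each $\gamma\in\Gamma_Y$ into $\gamma^{-1}\langle\sigma\rangle$, and it fixes $\gamma^p\in\langle\sigma\rangle$. Hence $\gamma^p=\gamma^{-p}$, so $\gamma^p=1$.

2. A non-trivial translation of $\PP^1$ fixes $\infty$ with multiplicity $2$. By~\cite[IV, Proposition 3]{Se} this is the average of the multiplicities of the elements $\gamma\sigma^j$. Each of these is at least $2$.

3. By item 2 and the Lefschetz formula, all $\gamma\sigma^j$ with $\gamma\notin\langle\sigma\rangle$ have trace zero on $H^1(Y,\overline{\mathbb Q}_\ell)$. So the character of $\Gamma_Y$ on a non-zero eigenspace of $\sigma$ vanishes outside $\langle\sigma\rangle$, and its scalar square is $n^2/|E_Y|$. As $\ell\ne p$, the statement follows from item 1.
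\end{proof}

Let $\T_n^{\rm qu}\subset\T_n$ be the locus where all tails are quadratic.

\begin{lemma}\label{Tq}
The locus $\T_n^{\rm qu}$ is closed, and its inclusion in $\T_n$ is an equivalence.
\end{lemma}
\begin{proof}
The locus is constructible. Suppose that a quadratic tail $Y$ specializes to a curve with tails $Y_i$. Then $\Gamma_Y$ acts absolutely irreducibly on $\bigoplus_i\Jac(Y_i)[\ell]$ and permutes the summands. So the stabilizer of $Y_i$ acts absolutely irreducibly on $\Jac(Y_i)[\ell]$, and $Y_i$ is quadratic by Lemma~\ref{quad}. Hence the locus is closed.

If a tail is not quadratic, then the class of $f$ modulo linear terms has finite stabilizer in the affine group. So the last step of the proof of Proposition~\ref{blocks} applies to the non-quadratic part of $\B(0;m)$, and this part has $H^*_c=0$. Now stratify $\T_n\setminus\T_n^{\rm qu}$ by the ranks of the quadratic and non-quadratic tails, and use (F1).
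\end{proof}

\subsection{Passage to Jacobians}

Let $\QQ_n$ be the image of $\T_n^{\rm qu}$ in the stack of principally polarized abelian varieties with an automorphism. It is proper. Its points are the pairs $(A,\sigma)$ with $A=\prod_{i=1}^s\Jac(Y_i)$, where the $Y_i$ are quadratic tails of total rank $n$. The decomposition of a principally polarized abelian variety into indecomposable factors is unique. All automorphisms below preserve the polarization.

\begin{lemma}\label{Tor}
The morphism $\T_n^{\rm qu}\to\QQ_n$ is an equivalence.
\end{lemma}
\begin{proof}
We use (F3). The stack lying over the point $(A,\sigma)$ is $[\Mb_{0,1+s}/H]$, where $H=\Aut(\coprod Y_i,\sigma)$. Its cohomology is $H^*(H)$. By the Torelli theorem, $\Aut(A,\sigma)$ is generated by its subgroup $H$ and the normal $2$-subgroup $\{\pm1\}^s$. So the two groups have the same cohomology with coefficients in $\F_p$.
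\end{proof}

\subsection{A second automorphism of order $p$}

Let $(A,\sigma)$ be a point of $\QQ_n$, and let $a$ be an automorphism of it with $a^p=1$. The products over the orbits of $a$ on the set of indecomposable factors will be called the {\em $a$-factors} of $A$. An $a$-factor is {\em scalar} if $a$ acts on it as a power of $\sigma$.

Let $H$ be a finite $p$-group with a normal subgroup $\langle\zeta,a\rangle\simeq(\Z/p)^2$, where $\zeta$ is central. Let $\SSS^H$ be the stack of pairs $(A,\sigma)$ in $\QQ_n$ with an action of $H$ such that $\zeta$ acts as $\sigma$ and $A$ is a single non-scalar $a$-factor.

\begin{prop}\label{flow}
We have $H^*_c(\SSS^H)=0$.
\end{prop}
\begin{proof}
Put $\SSS=\SSS^{\langle\zeta,a\rangle}$. Its points are of two kinds:
\begin{itemize}
\item[(i)] $A=\Jac(Y)$ for a quadratic tail $Y$, and $a\in\Gamma_Y\setminus\langle\sigma\rangle$;
\item[(ii)] $A=\Jac(Y')^p$ for a quadratic tail $Y'$, and $a$ is the cyclic permutation.
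\end{itemize}

{\em A parametrization.} Let $\LL$ be the stack of pairs $(Y',\tau)$, where $Y'$ is a quadratic tail of rank $n/p$ and $\tau$ is a $\Z/p$-torsor on its $x$-line of conductor at most $1$ at infinity. So $\tau$ is given by $u^p-u=cx$.

Pull $\tau$ back to $Y'\setminus\infty$. If $c\ne0$, we get the tail $y^p-y=f((u^p-u)/c)$. It is quadratic, since $(u^p-u)/c$ is additive in $u$. By item 2 of Lemma~\ref{quad} it has conductor $1$ over $Y'$. So the pullback always has conductor at most $1$, and the construction in the proof of Proposition~\ref{blocks} (the case $m_1=1$) extends it to a family of curves of compact type over $\LL$. This family has commuting automorphisms $\sigma$ and $a$. For $c=0$ the curve consists of $p$ copies of $Y'$ attached to a line. Taking Jacobians gives a morphism $\Phi:\LL\to\SSS$.

A point of kind (ii) comes from $Y'$ with trivial $\tau$. A point of kind (i) comes from $Y'=Y/a$ and the cover $Y/\sigma\to Y/\langle\sigma,a\rangle$. This $Y'$ is quadratic, because by Clifford's theorem the centralizer of $a$ in $\Gamma_Y$ acts absolutely irreducibly on $\Jac(Y)[\ell]^a$. By the Torelli theorem, $\Phi$ is therefore bijective on isomorphism classes. It is injective on automorphism groups, and each automorphism group in $\SSS$ is generated by the one in $\LL$ and the central element $-1$.

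\smallskip
{\em The morphism $\Phi$ is proper.} Let $(Y',\tau)$ be defined over the fraction field of a complete discrete valuation ring $R$, and suppose that its image extends to an $R$-point of $\SSS$. We may extend $R$. The stable limit of the covering curve is of compact type, and its components of positive genus form one orbit of $a$. Passing to the quotient by $a$, we see that $Y'$ has good reduction. Its special fibre is a quadratic tail $Y_0'$.

Choose the coordinate $x$ over $R$. We must show that $c\in R$. Otherwise the substitution $u=c^{1/p}w$ turns the equation of $\tau$ into one with reduction $w^p=x$. The function $x$ is not a $p$th power on $Y_0'$. So the stable limit has a component of positive genus with function field $k(Y_0')^{1/p}$, and $a$ acts trivially on it. This is impossible at a point of $\SSS$.

\smallskip
{\em The action of $H$.} At a point of $\SSS$ let $N$ be the set of automorphisms $\gamma$ of $(A,\sigma)$ of $p$-power order with $\gamma a\gamma^{-1}\in a\langle\sigma\rangle$. In case (i) we have $N=\Gamma_Y$. In case (ii) $N$ is the group generated by the diagonal copy of $\Gamma_{Y'}$, by $a$, and by $\mathrm{diag}(1,\sigma,\dots,\sigma^{p-1})$. By Lemma~\ref{quad}, in both cases $N$ is a group of order $pn^2$.

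The sets $N$ are the fibres of a finite unramified scheme over the reduced stack $\SSS$. Since their cardinality is constant, this scheme is \'etale. The stack $\SSS^H$ classifies homomorphisms $H\to N$ with $\zeta\mapsto\sigma$ and $a\mapsto a$. So it is finite \'etale over $\SSS$, and $-1$ acts trivially on the fibres. By (F3), the morphism $\LL\times_\SSS\SSS^H\to\SSS^H$ is an equivalence.

Fix $Y'$ and let $c$ vary in $\A^1$. The monodromy of $N$ preserves the normal series $1\subset\langle a\rangle\subset N_0\subset N$, in which $N_0$ is the centralizer of $a$ and each term is normal in the next. It is trivial on $\langle a\rangle$. It is trivial on $N_0/\langle a\rangle$, because this group acts faithfully on the constant space $A[\ell]^a=\Jac(Y')[\ell]$. It is trivial on $N/N_0$, which the commutator with $a$ embeds in $\langle\sigma\rangle$. Hence the monodromy group is a $p$-group~\cite[Theorem 5.3.2]{Go}.

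So the fibre of $\LL\times_\SSS\SSS^H$ over $Y'$ is the quotient by $\Aut\tau=\Z/p$ of a cover as in Lemma~\ref{line}. We conclude by (F1) and (F2).
\end{proof}

\subsection{Comparison with the general linear group}

We use the following theorem, see~\cite{Dw}. Let $G$ be a finite group of order divisible by $p$, and let $\Delta(G)$ be the simplicial complex of chains of non-trivial $p$-subgroups of $G$. Then the natural map to equivariant cohomology is an isomorphism:
\begin{equation}\label{ample}
H^*(G)\xrightarrow{\ \sim\ }H^*_G(\Delta(G)).
\end{equation}

\begin{Th}\label{tails}
For every $n\ge1$ the map $H^*(\GL_n(\K))\to H^*(\T_n)$ is an isomorphism.
\end{Th}
\begin{proof}
Let $X\to\QQ_n$ be the $\GL_n(\K)$-torsor of bases of $A[\ell]$. It is a proper algebraic space, since $\ell\ge3$. Let $P\subset\GL_n(\K)$ be a $p$-subgroup that contains the scalar $\zeta$, and let $C(P)$ be its centralizer. The stack $\QQ_n^P=[X^P/C(P)]$ classifies pairs $(A,\sigma)$ with an action of $P$ such that $A[\ell]\simeq\K^n$ as a $P$-module. We prove the statement
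\begin{equation}\label{claim}
\QQ_n^P\longrightarrow BC(P)\quad\text{is an equivalence}
\end{equation}
by induction on $n$ and, for fixed $n$, by descending induction on $|P|$. By Lemmas~\ref{Tq} and~\ref{Tor}, the case $P=\langle\zeta\rangle$ gives the theorem.

\smallskip
{\em The first case: $P$ is not cyclic.} Since $p$ is odd, $P$ has a normal subgroup $E\simeq(\Z/p)^2$, see~\cite[Theorem 5.4.10]{Go}. Choose $a\in E\langle\zeta\rangle$ whose image in $P/\langle\zeta\rangle$ is central and non-trivial. Then $\langle\zeta,a\rangle\simeq(\Z/p)^2$ is normal in $P$.

Let $\QQ'\subset\QQ_n^P$ be the locus where all $a$-factors are scalar. On it we have $A=\prod_{i\in\Z/p}A_i$, where $a=\sigma^i$ on $A_i$. Let $V_i\subset\K^n$ be the corresponding eigenspaces of $a$. They have dimensions $n_i<n$.

If $a$ is central, let $P_i$ be the image of $P$ in $\GL(V_i)$. Then
$$
\QQ'=\prod_{n_i>0}\QQ_{n_i}^{P_i},\qquad C(P)=\prod_{n_i>0}C(P_i).
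$$
If $a$ is not central, then $P$ permutes the $A_i$ transitively, and $A$ is induced from $A_0$. Then $\QQ'=\QQ_{n_0}^{P_0}$ and $C(P)=C(P_0)$, where $P_0$ is the image in $\GL(V_0)$ of the centralizer of $a$ in $P$. In both cases $\QQ'$ is closed, and $\QQ'\to BC(P)$ is an equivalence by induction.

It remains to show that $H^*_c(\QQ_n^P\setminus\QQ')=0$. We stratify by the number $d$ of $a$-factors. The symmetric idempotents of $A$ that commute with $a$ form a finite unramified scheme with fibres of cardinality $2^d$. So it is \'etale on each stratum, and the $a$-factors vary in families. They form a locally constant $P$-set, and being scalar is a locally constant condition.

Fix the isomorphism class of this $P$-set $J$. The corresponding locus is the quotient by $\Aut_P(J)$ of an open and closed substack of a product indexed by the orbits in $J$. The term for an orbit classifies one $a$-factor with an action of its stabilizer $H\supset\langle\zeta,a\rangle$. Outside $\QQ'$ at least one of these $a$-factors is non-scalar. So the vanishing follows from Proposition~\ref{flow} and (F1).

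\smallskip
{\em The second case: $P$ is cyclic}, of order $p^e$. The polynomial $T^{p^{e-1}}-\zeta$ is irreducible over $\K$. So $P$ generates a field $\K'$ of degree $p^{e-1}$ over $\K$. The group $C=C(P)$ equals $\GL_m(\K')$ with $m=n/p^{e-1}$, and $P$ is the Sylow $p$-subgroup of its centre.

Let $A$ be a point of $\QQ_n^P$. The stabilizer in $P$ of a factor $\Jac(Y)$ acts faithfully on it, because $\zeta$ does. Since $\Gamma_Y$ has exponent $p$, this stabilizer is $\langle\zeta\rangle$. So $A$ is induced from the action of $\langle\zeta\rangle$ on a product $\prod_j\Jac(Y_j)$ of total rank $m$.

If $m=1$, then $\QQ_n^P$ has a single point, because $y^p-y=x^2$ is the only tail of rank $1$. Its automorphism group lies between $P$ and the cyclic group $C$. So~\eqref{claim} holds.

Let $m\ge2$. Then either there are at least two tails $Y_j$, or there is one with $\Gamma_{Y_j}\ne\langle\sigma\rangle$. So for every $z\in X^P$ the order of $C_z/P$ is divisible by $p$, where $C_z$ is the stabilizer. The same is true for $C/P$. Let $Z$ be either $X^P$ or a point. Consider the complex of $C$-equivariant sheaves on $Z$
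$$
\F_p\longrightarrow\bigoplus_{P_0}\F_{p,\,Z^{P_0}}\longrightarrow\bigoplus_{P_0\subsetneq P_1}\F_{p,\,Z^{P_1}}\longrightarrow\cdots,
$$
where the sums run over chains of $p$-subgroups of $C$ that strictly contain $P$. Its stalk at $z$ is the augmented cochain complex of $\Delta(C_z/P)$. By~\eqref{ample} this stalk has zero hypercohomology for the group $C_z/P$. As $P$ is central, the Hochschild--Serre spectral sequence gives the same for $C_z$. Hence the direct image of the complex on the coarse space of $[Z/C]$ is zero.

We obtain a spectral sequence that converges to $H^*_C(Z)$. Its first page consists of the groups $H^*_N(Z^{P_j})$, where $N\subset C$ is the stabilizer of a chain $P_0\subsetneq\dots\subsetneq P_j$. The group $C(P_j)$ is a normal subgroup of $N$, and~\eqref{claim} holds for $P_j$ by induction. Therefore $H^*(N)\to H^*_N(X^{P_j})$ is an isomorphism. Comparing the spectral sequences for the two choices of $Z$ gives~\eqref{claim} for $P$.
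\end{proof}

\section{The stable cohomology}\label{S6}

We now combine Theorems~\ref{stab}, \ref{reduce} and~\ref{tails}.

\subsection{The local formula}

Let $\mathcal A=\varinjlim_gH_*(\Mb_{g,1})$, where the limit is taken over the stabilization maps. This is a connected graded commutative algebra. The morphisms $\T_n\to\Mb_{n(p-1)/2,1}$ that forget $\sigma$ are compatible with products. So the images of all $H_*(\T_n)$ span a subalgebra $\mathcal A^{\rm loc}\subset\mathcal A$.

\begin{Th}\label{local}
We have $\mathcal A=\mathcal A^{\rm loc}$.
\end{Th}
\begin{proof}
We use induction on the degree $q\ge1$. Let $x\in H_q(\Mb_{g,1})$ with $g\ge3q+1$.

Define $\beta:\Mb_{g,1}\to\W_{g,2g}$ by attaching $p$ copies of the curve to the points of $\F_p\subset\PP^1$. We mark $\infty$, and $\sigma$ acts by translation by $1$. For the morphism~\eqref{alpha} we have, by Lemma~\ref{quot},
$$
\alpha\beta=\mathrm{id},\qquad \alpha\mu=\Fr\circ\,\mathrm{pr}_1 .
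$$
Here $\Fr$ sends $C$ to $C^{(p)}$. It is a universal homeomorphism, so $\Fr_*$ is bijective.

The stack $\T_{2g}$ is connected by Theorem~\ref{tails}. So by Theorem~\ref{reduce} we can write
$$
\beta_*x=\mu_*\Big(x'\otimes[\mathrm{pt}]+\sum_jx_j\otimes t_j\Big),\qquad t_j\in H_{>0}(\T_{2g}).
$$
Applying $\alpha_*$ gives $x=\Fr_*x'$. Now forget $\sigma$. By (F4), $\beta_*x$ becomes the class $[p]x$ obtained from $x$ by the $p$-fold diagonal followed by the product. We get the {\em local formula}
\begin{equation}\label{locform}
[p]x=\Fr_*^{-1}x+\sum_jx_j\,t_j\qquad\text{in }\mathcal A .
\end{equation}

The class $[p]x$ is the sum of $px=0$ and of products of classes of degree less than $q$. The $x_j$ also have degree less than $q$. By induction, $\Fr_*^{-1}x\in\mathcal A^{\rm loc}$. By Theorem~\ref{stab}, every element of $\mathcal A$ of degree $q$ has this form.
\end{proof}

\subsection{The monodromy homomorphism}

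We define the map~\eqref{chi}. Put $G=\GL_{2g}(\F_\ell)$. Let $\widetilde\M$ be the normalization of $\Mb_{g,n}$ in the $G$-torsor of bases of $\Jac[\ell]$ over $\M_{g,n}$. The reduced geometric fibres of $[\widetilde\M/G]\to\Mb_{g,n}$ are the classifying stacks of the inertia groups. The Jacobian extends to a semi-abelian scheme, so these groups are unipotent~\cite[IX]{SGA7}. Hence they are $\ell$-groups, and they are trivial over curves of compact type. So this morphism is an equivalence, and $[\widetilde\M/G]\to BG$ defines $\chi^*$. It is compatible with forgetting marked points.

We recall Quillen's results~\cite[Theorems 3 and 4]{Q} in the form that we need.

\begin{enumerate}
\item[(Q1)] The algebra $\bigoplus_{n\ge0}H_*(\GL_n(\K))$ is generated by $H_*(\GL_1(\K))=H_*(\langle\zeta\rangle)$.
\item[(Q2)] Let $U$ be the space of coinvariants of $\F_p^*$ in $H_{>0}(\Z/p)$. It has one basis element in each of the degrees $2j(p-1)-1$ and $2j(p-1)$, $j\ge1$. The inclusion $\langle\zeta\rangle\subset\GL_{p-1}(\F_\ell)$ identifies $H_*(\GL_\infty(\F_\ell))$ with the free graded commutative algebra on $U$. The group $H_*(\GL_m(\F_\ell))$ embeds in it as the span of the monomials with at most $m/(p-1)$ factors. The ring $H^*(\GL_\infty(\F_\ell))$ is~\eqref{ring}.
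\end{enumerate}

\begin{Th}\label{main}
Let $k$ be an algebraically closed field of characteristic $p>2$, and let $\ell$ be an odd prime that generates $(\Z/p^2)^*$. For $g\ge\max(2,3q+1)$ and every $n\ge0$ the map
$$
\chi^*:H^q(\GL_{2g}(\F_\ell),\F_p)\longrightarrow H^q_{\text{\rm \'et}}(\Mb_{g,n,k},\F_p)
$$
is an isomorphism. In this range of degrees the cohomology ring is given by~\eqref{ring}.
\end{Th}
\begin{proof}
By Theorem~\ref{stab} we may take $n=1$, and then $H_q(\Mb_{g,1})=\mathcal A_q$.

Let $Y_1$ be the tail $y^p-y=x^2$. By Theorem~\ref{local}, Theorem~\ref{tails} and (Q1), the algebra $\mathcal A$ is generated by the image of the map $H_*(\Z/p)\to\mathcal A$ given by the action of $\sigma$ on $(Y_1,\infty)$. For $c\in\F_p^*$ the automorphism $(x,y)\mapsto(\sqrt c\,x,cy)$ of $Y_1$ conjugates $\sigma$ to $\sigma^c$. So in positive degrees this map factors through $U$. Hence $\mathcal A_q$ is spanned by the monomials of degree $q$ in the basis of $U$.

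Such a monomial has $r\le q/(2p-3)$ factors, so $r(p-1)/2\le g$. Take a curve of compact type and genus $g$ whose components of positive genus are $r$ copies of $Y_1$ and some smooth elliptic tails. The monomial is represented in $H_q(\Mb_{g,1})$ through the action of $(\Z/p)^r$ on this curve. The group $\Jac(Y_1)[\ell]$ is $\K$, with $\sigma$ acting as $\zeta$. So the dual map $\chi_*$ sends this class to the same monomial in $H_q(\GL_{2g}(\F_\ell))$.

By (Q2) these monomials form a basis of $H_q(\GL_{2g}(\F_\ell))=H_q(\GL_\infty(\F_\ell))$. Thus $\chi_*$ sends a spanning family to a basis, and so it is an isomorphism.
\end{proof}

\begin{cons}
Let $g\ge\max(2,3q+1)$. The part of $H^q(\Mb_{g,n},\oo)$ on which Frobenius is bijective is the component of degree $q$ of~\eqref{ring}, tensored with $k$. In particular, Frobenius is nilpotent on this group if $0<q<2p-3$, and $H^{2p-3}(\Mb_{g,n},\oo)\ne0$ for $g\ge6p-8$.
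\end{cons}
\begin{proof}
The stack is proper, so its coherent cohomology groups are finite-dimensional. Hence the Artin--Schreier sequence identifies this part with $H^q(\Mb_{g,n},\F_p)\otimes k$.
\end{proof}

\end{document}
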